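\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\renewcommand\Pr{\mathbb P}
\newcommand\eps{\varepsilon}
\newcommand\la{\lambda}
\newcommand\Z{{\mathbb Z}}
\newcommand\RR{{\mathbb R}}
\newcommand\DD{{\mathbb D}}
\newcommand\cH{{\mathcal H}}
\newcommand\cL{{\mathcal L}}
\newcommand\cF{{\mathcal F}}
\newcommand\vecp{{\bf p}}
\newcommand\vecq{{\bf q}}
\newcommand\Ob{O_{\mathrm b}}
\newcommand\Ow{O_{\mathrm w}}
\newcommand\Armb{\mathrm{Arm}_{\mathrm b}}
\newcommand\Armw{\mathrm{Arm}_{\mathrm w}}
\newcommand\Inf{\mathrm{Inf}}

\begin{document}
\title{Percolation on polygon configurations without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
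\maketitle

\begin{abstract}
Bollob\'as and Riordan proved that self-dual hyperlattice percolation models are critical, and conjectured that the non-degenerate ones have the box-crossing property. We describe the phase transition of \emph{every} hyperlattice percolation model, assuming neither self-duality, symmetry, positive correlation nor non-degeneracy. For all non-degenerate critical models we obtain power-law bounds on the radius, and we prove the box-crossing property up to an area-preserving linear map that may depend on the scale. We remove this map, and so prove the conjecture, for site percolation on an arbitrary periodic triangulation, and for models with a rotation of order at least three that preserves or exchanges the colours. The conjecture in its full generality remains open.
\end{abstract}

\tableofcontents

\section{Introduction}

In 1978 Russo~\cite{Russo} and Seymour and Welsh~\cite{SW} showed that, for percolation on the square lattice, a lower bound on the probability of crossing a square gives one for crossing a long rectangle. Two years later Kesten~\cite{Kesten} used this to find the critical probability for bond percolation, and such `RSW' estimates have been the basis of the critical theory in the plane ever since. Their proofs rely on symmetry. Kesten's book~\cite{KestenBook} requires an axis of reflection. The theorem of K\"ohler-Schindler and Tassion~\cite{KST} dispenses with independence altogether, but asks for positive association and the symmetries of $\Z^2$, as does its recent application by Baldasso~\cite{Baldasso}.

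In 2010 Bollob\'as and Riordan~\cite{BR} introduced hyperlattice percolation, generalizing models of Ziff and Scullard~\cite{ZS}. Here the polygons of a periodic arrangement independently connect their corners according to arbitrary planar rules, so increasing events may be negatively correlated. The main theorem of~\cite{BR} is that a self-dual model of this kind is critical. The proof goes through an RSW theorem in which self-duality takes the place of symmetry. It says nothing about the orientation or aspect ratio of the rectangles that are crossed, and the paper ends with the conjecture that rectangles of every fixed shape are crossed with probability bounded away from $0$ and $1$. Grimmett and Manolescu~\cite{GM1,GM2} have since proved this for inhomogeneous bond percolation on the square, triangular and hexagonal lattices, and on a large class of isoradial graphs, using the star--triangle transformation.

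Without symmetry or self-duality, the known results are qualitative. For Bernoulli percolation on a periodic plane graph the transition is sharp~\cite{Menshikov,AB}, and the primal and dual critical probabilities sum to $1$; see Sheffield~\cite{Sheffield} and Duminil-Copin, Raoufi and Tassion~\cite{DRT}. A recent preprint of OpenAI~\cite{OAIqt} shows that critical bond percolation has no infinite cluster on any quasi-transitive graph with $p_c<1$. We know of no crossing estimate at the critical point of a general periodic plane graph.

In this paper we show that periodicity and independence are enough. Before giving the definitions, let us mention two special cases.

\begin{example}
Take bond or site percolation at $p_c$ on any periodic plane graph with bounded faces. We shall see that the probability that the cluster of a given vertex reaches distance $r$ lies between two negative powers of $r$. Moreover, every rectangle is crossed with probability bounded away from $0$ and $1$ at all large scales, provided that at each scale we first apply a suitable linear map of determinant $1$. The same holds if the edges are replaced by polygons with any non-degenerate connection rules.
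\end{example}

\begin{example}
Colour the vertices of a periodic plane triangulation black or white by tossing fair coins. This is the setting in which Beffara~\cite{Beffara} discusses the universality of Smirnov's theorem~\cite{Smirnov}. We shall show that no linear map is needed here: the box-crossing property holds in its usual form, however asymmetric the triangulation.
\end{example}

Two ideas from earlier work play a central part. The first is the method of~\cite{BR} for joining two crossings, by throwing an independent path across the gap between them. The second, used only for triangulations, is an orthogonality relation from OpenAI's preprint on Voronoi percolation~\cite{OAIcardy}. What we add is a form of the gap argument that needs neither matching horizontal and vertical crossing estimates nor the `malleability' assumed in~\cite{BR}; an extremal choice of shape that replaces self-duality; and the observation that orthogonality bounds the eccentricity of this shape.

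The results are stated in Section~\ref{sec_mod}, and Section~\ref{sec_col} collects some standard tools. In Section~\ref{sec_RSW} we prove the rectangle-crossing lemma, and in Section~\ref{sec_shape} we find the shapes to which it applies. The phase diagram is deduced in Section~\ref{sec_deduce}, and the critical estimates in Section~\ref{sec_crit}. Section~\ref{sec_conj} treats the conjecture.

\section{The model and results}\label{sec_mod}

We recall the definitions from~\cite{BR}. A \emph{plane hyperlattice} $\cH$ is a connected, locally finite cubic plane graph whose faces are bounded polygons, properly coloured black, white and grey. The whole picture is invariant under a lattice $\cL$ of translations. The black faces are the \emph{vertices}, the white faces the \emph{dual vertices}, and the grey faces the \emph{hyperedges}. Black and white faces alternate around each grey face.

A \emph{state} of a hyperedge is a non-crossing partition of its incidences with vertices. It determines a dual non-crossing partition of its incidences with dual vertices. The \emph{top} state has one part, and the \emph{bottom} state consists of singletons. A \emph{probability vector} $\vecp$ gives a distribution on states for each $\cL$-orbit of hyperedges, and in the model $\cH(\vecp)$ the hyperedges choose their states independently with these distributions. Vertices in the same part are joined, and this defines \emph{open paths} and \emph{open clusters}. The dual partitions define the \emph{dual model} in the same way. Bond and site percolation on periodic plane graphs are special cases.

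A model is \emph{non-degenerate} if all top and bottom states have positive probability. It \emph{percolates} if there is almost surely an infinite open cluster. It has \emph{exponential decay} if there are $C,\alpha>0$ such that the cluster of any given vertex has at least $n$ vertices with probability at most $Ce^{-\alpha n}$.

States are ordered by refinement, with the top state greatest. We write $\vecq\succ\vecp$ if, for each hyperedge, every non-trivial upset of states is strictly more likely under $\vecq$ than under $\vecp$. For $0<\eps\le1$, let $\vecp^{+\eps}$ be obtained from $\vecp$ by independently resetting each hyperedge to its top state with probability $\eps$. Define $\vecp^{-\eps}$ similarly, using the bottom state. If $\vecq\succ\vecp$, then $\vecq$ stochastically dominates $\vecp^{+\eps}$ for small $\eps$.

Our first result has no hypotheses.

\begin{theorem}\label{th1}
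Every hyperlattice percolation model $\cH(\vecp)$ is of exactly one of the following types.
\begin{itemize}
\item \emph{Subcritical:} it has exponential decay, and its dual percolates.
\item \emph{Supercritical:} it percolates, and its dual has exponential decay.
\item \emph{Critical:} neither it nor its dual has exponential decay, and for every $0<\eps\le 1$ the model $\cH(\vecp^{+\eps})$ is supercritical and $\cH(\vecp^{-\eps})$ is subcritical.
\end{itemize}
In the critical case, $\cH(\vecq)$ is supercritical whenever $\vecq\succ\vecp$, and subcritical whenever $\vecq\prec\vecp$.
\end{theorem}

Two models are \emph{equivalent} if they can be coupled so that each open path of either lies within a fixed Hausdorff distance of an open path of the other. A model is \emph{approximately self-dual} if its dual is equivalent to an isomorphic copy of the model; this includes the self-dual case. Equivalence preserves percolation, so such a model is neither subcritical nor supercritical.

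\begin{corollary}\label{c1}
Every approximately self-dual hyperlattice percolation model is critical.\hfill$\Box$
\end{corollary}

This contains the main results of~\cite{BR}, Theorems 2.1 and 2.2, and removes the malleability assumption from the latter. It also has content for degenerate models, for which there may be no $\vecq\succ\vecp$ at all.

We turn to the critical models themselves. For a parallelogram $R$ with a distinguished pair of opposite sides, let $H(R)$ be the event that $R$ is crossed between these sides. (Crossings are defined precisely in Section~\ref{sec_col}.) Write $v\to r$ for the event that the open cluster of the vertex $v$ reaches distance $r$ from $v$.

\begin{theorem}\label{th2}
Let $\cH(\vecp)$ be non-degenerate and critical. There are linear maps $S_\la$ of determinant $1$ such that, for every rectangle $R$,
\begin{equation}\label{box}
 0<\liminf_{\la\to\infty}\Pr\bigl(H(\la S_\la R)\bigr)\le\limsup_{\la\to\infty}\Pr\bigl(H(\la S_\la R)\bigr)<1.
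\end{equation}
There is an $\alpha>0$ such that $\|S_\la\|=O(\la^{1-\alpha})$. Also, for each vertex $v$ there is a $c>0$ such that $c/r\le\Pr(v\to r)\le r^{-\alpha}$ for all large $r$.
\end{theorem}

The last statement was proved in~\cite[Theorem 8.1]{BR} for malleable self-dual models. Conjecture 8.2 of~\cite{BR} is that, for non-degenerate approximately self-dual models, \eqref{box} holds with $S_\la$ the identity. We prove this in two cases.

\begin{theorem}\label{th3}
The bounds \eqref{box} hold with $S_\la$ the identity for
\begin{enumerate}
\item[\textup{(a)}] any non-degenerate critical model that, after a linear change of coordinates, has a rotation through an angle $\theta\notin\pi\Z$ mapping it to a model equivalent to itself or to its dual;
\item[\textup{(b)}] site percolation with $p=1/2$ on any plane triangulation with a lattice of translational symmetries.
\end{enumerate}
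\end{theorem}

Case (a) covers all non-degenerate models that are self-dual under a quarter turn, and the `competing bonds' model of~\cite[Example 1.1]{BR} at $p=1/2$. Case (b) is the example given in~\cite{BR} to motivate approximate self-duality.

\section{Colourings and a finite-size criterion}\label{sec_col}

As in~\cite[Section 4]{BR}, we realize a model as a random black/white colouring of the plane. Each grey face is subdivided, periodically and keeping the map cubic. Each state is represented by a colouring of the subfaces in which black paths induce the given partition and white paths its dual. The top state is all black and the bottom state all white. (A hyperedge with only one incidence has only one state, and we colour it by tossing a coin.) Faces are closed sets, and \emph{crossings} are monochromatic paths in the plane. Open clusters correspond to black clusters, and passing to the dual exchanges the colours. Thus each result below has a counterpart with black and white interchanged.

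Shapes are taken in general position with respect to the map. This can be arranged by arbitrarily small perturbations, for which our estimates leave room. A parallelogram then has either a black horizontal crossing or a white vertical one, but not both, and similarly for circuits and radial crossings of an annulus.

Call the model \emph{black-positive} if every grey face is entirely black with probability at least some $p_0>0$. Ordering colourings by inclusion of their black sets, we have the following substitute for Harris's Lemma.

\begin{lemma}[{\cite[Lemma 3.1]{BR}}]\label{harris}
In a finite product of finite posets, with a product measure under which each factor has a greatest element of probability at least $p_0$, any two upsets satisfy $\Pr(E\cap F)\ge(\Pr(E)\Pr(F))^{\lceil2/p_0\rceil}$.\hfill$\Box$
\end{lemma}

Fix $d$ such that every face has diameter at most $d$, and every point is within distance $d$ of $\cL$. Let $\DD$ be the closed unit disc. A \emph{shape} is a convex body $K$ with $K=-K$. We write $r(K)$ for its inradius and $|K|$ for its area, and call $K$ \emph{thick} if $r(K)\ge1000d$. Let $\Armb(K)$ be the event that a black path joins $K$ to the boundary of $2K$, and $\Ob(K)$ the event that a black circuit in $2K$ surrounds $K$. The white versions are $\Armw(K)$ and $\Ow(K)$.

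The next lemma is standard. What matters is that its constant does not depend on the shape.

\begin{lemma}\label{fsc}
There is an absolute constant $c_0>0$ such that, if $\Pr(\Armb(K))<c_0$ for some thick shape $K$, then the model has exponential decay.
\end{lemma}
\begin{proof}
By John's theorem we may choose coordinates in which $\DD\subset K\subset\sqrt2\,\DD$. By thickness, faces now have diameter less than $1/500$, and each $u\in\Z^2$ is within $1/500$ of some $z_u\in\cL$. The sets $z_u+K$ cover the plane. Call $u$ \emph{bad} if the translate of $\Armb(K)$ by $z_u$ holds. For points at mutual distance at least $7$ these events are independent.

Consider a black cluster of diameter more than $6$. The points $u$ for which $z_u+K$ meets it are all bad, and form a connected set in the graph joining points of $\Z^2$ at distance at most $3$. If the cluster has $n$ vertices, this set has size at least a constant times $n$. There are at most $C^m$ connected sets of size $m$ containing a given point, with $C$ absolute, and each contains at least $m/200$ points at mutual distance at least $7$. So it suffices to have $Cc_0^{1/200}<1$.
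\end{proof}

\begin{lemma}\label{peierls}
If the dual of a model has exponential decay, then the model percolates.
\end{lemma}
\begin{proof}
A white circuit surrounding $r\DD$ meets the positive $x$-axis at some distance $s\ge r$ from the origin, and has diameter at least $s$. By a union bound, the probability that there is such a circuit tends to $0$ as $r\to\infty$. If there is none, then $r\DD$ meets an infinite black cluster.
\end{proof}

\section{A rectangle-crossing lemma}\label{sec_RSW}

Throughout this section the model is black-positive and does not have exponential decay. We shall show that, if black paths at some scale are not confined to a single direction, then there are black circuits at a comparable scale.

\subsection{Visible events}

The argument compares probabilities of very different sizes, and is clearest in a limit. A \emph{scaling sequence} is a sequence $(T_n)$ of invertible linear maps with $r(T_n\DD)\to\infty$. Given such a sequence, we view the $n$th copy of the colouring through $T_n^{-1}$, and we use these rescaled coordinates for the rest of the section. Thus faces have diameter $o(1)$, every point is within $o(1)$ of $\cL$, and any fixed shape is thick for large $n$.

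Fix a non-principal ultrafilter on $\mathbb N$, and write $\lim$ for the limit along it. An event depending on $n$ is \emph{visible} if its probability has a positive limit, and \emph{negligible} otherwise. We use three facts repeatedly.
\begin{enumerate}
\item[(V1)] A finite union of negligible events is negligible.
\item[(V2)] A finite intersection of visible increasing events is visible.
\item[(V3)] Let $R$ be an $a$-by-$b$ rectangle, and let $R'$ be an $a'$-by-$b'$ rectangle in any position, with $a'<a$ and $b'>b$, both with sides parallel to the axes. Then $\lim\Pr(H(R'))\ge\lim\Pr(H(R))$ for black horizontal crossings. The analogue holds for vertical crossings, and in any fixed linear coordinates.
\end{enumerate}
Here (V2) follows from Lemma~\ref{harris}. For (V3), note that when $n$ is large some lattice translate of $R$ runs right through $R'$.

A linear functional $f$ is \emph{active} if, for some $\delta,D>0$, it is visible that $D\DD$ contains a black path on which $f$ varies by at least $\delta$. The scaling sequence is \emph{full} if every non-zero linear functional is active.

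Mark a point in each black face, periodically, and identify the vertex with this point. Let $k$ be the number of $\cL$-orbits of vertices. A vector $v$ is a \emph{step} if there is a $D$ such that, for every $\eta>0$, the following is visible: $D\DD$ contains a black path from a vertex $u$ to a vertex $u+w$, where $w\in\cL$ and $|w-v|<\eta$.

\begin{lemma}\label{steps}
If the scaling sequence is full, then the steps span the plane.
\end{lemma}
\begin{proof}
It suffices to find, for each active $f$, a step $v$ with $f(v)\ne0$. A black path can leave a grey face only through a black face. So a path on which $f$ varies by $\delta$ passes through the faces of $k+1$ vertices whose $f$-values differ pairwise by at least $\delta/(2k)$. Two of these lie in the same orbit. Hence it is visible that $(D+1)\DD$ contains a black path between vertices whose difference lies in $\cL$ and in the compact set $\{w:|w|\le2D+2,\ |f(w)|\ge\delta/(2k)\}$. By compactness and (V1), some point of this set is a step.
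\end{proof}

\subsection{Closing a gap}

\begin{theorem}\label{rsw}
If the scaling sequence is full, then $\Ob(M\DD)$ is visible for all sufficiently large $M$.
\end{theorem}

The plan is to find the least height at which a strip is visibly crossed, and to show that crossings at slightly different levels can be joined. The joined crossings have a greater vertical extent than one crossing needs, and this excess lets us chain crossings together. The use of a small gap and of a translated independent path follows~\cite[Section 5]{BR}.

\begin{proof}
\emph{1. Choosing the strip.}
Take linearly independent steps $v_1,v_2$, and non-zero functionals $f_i$ with $f_i(v_i)=0$. By Lemma~\ref{fsc}, $\Armb(r\DD)$ is visible for every $r$. So for at least one $i$, there are visibly black paths, in bounded regions, on which $f_i$ varies by any prescribed amount. After a rotation and a dilation we may assume that $v_i=(0,1)$, so that $f_i$ is a multiple of the coordinate $x$. Let $D$ be as in the definition of this step.

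For $a>0$ let $\beta(a)$ be the infimum of those $b$ for which some $a$-by-$b$ rectangle visibly has a black horizontal crossing. By our choice of coordinates and (V1), $\beta(a)$ is finite. It is non-decreasing, so we may fix a point of continuity $a>4D+4$. Write $\beta=\beta(a)$, and set
\[
 I=\lceil\beta\rceil+5,\qquad N=\lceil12ka(\beta+2)(I+1)\rceil,\qquad s=1/N,\qquad \eta=s/10.
\]
In the strip $\Sigma=[0,a]\times\RR$, consider the rectangles
\begin{align*}
 R_i&=[0,a]\times[is,\ is+\beta+\eta] &&(0\le i\le N),\\
 U_i&=[0,a]\times[is+3\eta,\ (i+1)s+\beta-2\eta] &&(0\le i<N).
\end{align*}
They lie in $W=[0,a]\times[0,\beta+2]$, and each $U_i$ has height $\beta+s/2$. We claim that
\begin{equation}\label{claim}
 \text{some $U_i$ visibly has a black vertical crossing.}
\end{equation}
Suppose that this is false.

\smallskip
\emph{2. Finding a small gap.}
By continuity of $\beta$ at $a$ and (V3), each $R_i$ visibly has a black horizontal crossing. By the definition of $\beta$, outside a negligible event we have:
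\begin{equation}\label{tall}
 \begin{array}{l}
 \text{for each $i$, every black horizontal crossing of $R_i$}\\
 \text{comes within $3\eta$ of both its top and its bottom.}
 \end{array}
\end{equation}
When \eqref{tall} holds, a connected black subset of $\Sigma$ containing horizontal crossings of $R_i$ and $R_{i+1}$ also contains a vertical crossing of $U_i$.

By (V1) and (V2), it is visible that all the $R_i$ are crossed, \eqref{tall} holds, and no $U_i$ is crossed vertically. On this event the crossings of $R_i$ are disjoint from those of $R_{i+1}$. They lie below them in $\Sigma$, since $3\eta<s$. Let $A_i$ be the part of $\Sigma$ on or below the lowest crossing of $R_i$, and $B_i$ the part on or above the highest crossing of $R_{i+1}$. Then $A_i\cap B_i=\emptyset$. The gaps $G_i=\Sigma\setminus(A_i\cup B_i)$ lie in $W$, and $G_i\cap G_j=\emptyset$ for $j\ge i+2$.

Let $\rho=\rho_n$ be the number of points of $\cL$ per unit area. The rectangle $W$ contains $(1+o(1))k\rho a(\beta+2)$ vertices, and some gap contains at most a fraction $2/N$ of them. By (V1) we may fix $i$ such that, dropping the subscript, the following event $F$ is visible: $R_i$ and $R_{i+1}$ are crossed, $A\cap B=\emptyset$, and $G$ contains at most $\rho/(4(I+1))$ vertices.

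\smallskip
\emph{3. Crossing the gap.}
Let $\omega$ and $\xi$ be independent configurations. Since $(0,1)$ is a step, it is visible that $\omega\in F$ and that $\xi$ has a black path $P\subset D\DD$ from a vertex $u$ to $u+w$, with $w\in\cL$ and $|w-(0,1)|<1/(2I)$. We choose $P$ as a function of $\xi$ alone.

Fix such $\omega$ and $\xi$. There are $(1+o(1))\rho$ points $q$ of $u+\cL$ in the square $[(a-1)/2,(a+1)/2]\times[-2,-1]$. For each of them, the sequence $q,q+w,\ldots,q+Iw$ starts in $A$, ends in $B$, and stays within distance $1$ of the line $x=a/2$. At most $\rho/4$ of these sequences have a term in $G$. Each of the others has a term $q'\in A$ with $q'+w\in B$, and any given $q'$ arises from at most $I$ starting points. So for at least $\rho/(2I)$ vectors $z=q'-u\in\cL$, the path $P+z$ starts in $A$, ends in $B$, and stays at distance at least $1$ from the sides of $\Sigma$.

All these $z$ lie in a fixed bounded set, which contains $O(\rho)$ points of $\cL$. By averaging, a single deterministic $z=z_n$ works with visible probability. Replace $\xi$ and $P$ by their translates through $z$, which does not change the distribution of $\xi$. Then the following event $E$ is visible: $\omega\in F$, and the black path $P=P(\xi)$ runs from $A(\omega)$ to $B(\omega)$, keeping distance at least $1$ from the sides of $\Sigma$.

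\smallskip
\emph{4. Combining the configurations.}
Set $A(\omega)=\Sigma$ if $R_i$ is not crossed, and $B(\omega)=\Sigma$ if $R_{i+1}$ is not. Let $X(\omega)$ and $Y(\omega)$ be the sets of faces of $\cH$ meeting $A(\omega)$ and $B(\omega)$, respectively. We need three properties of $A$ and $X$, which hold equally for $B$ and $Y$.
\begin{enumerate}
\item[(S1)] If $\omega'$ agrees with $\omega$ on $X(\omega)$, then $A(\omega')=A(\omega)$.
\item[(S2)] Recolouring a face black can only shrink $A$ and $X$.
\item[(S3)] If we recolour one face $f\in X(\omega)$, then $f$ remains in $X$.
\end{enumerate}
For (S1) we may assume that $R_i$ is crossed in $\omega$. The lowest crossing in $\omega$ is black in $\omega'$, so $A(\omega')\subset A(\omega)$. Hence the lowest crossing in $\omega'$ is black in $\omega$, and the reverse inclusion follows. Property (S2) is clear. If (S3) failed, then (S1) applied to the new configuration would show that $X$ had not changed, a contradiction.

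Let $\omega*\xi$ agree with $\omega$ on $X(\omega)\cup Y(\omega)$, and with $\xi$ elsewhere. By (S1), whether $X\cup Y$ equals a given set depends only on the faces in that set. Therefore $\omega*\xi$ has the distribution of the model.

Suppose that $(\omega,\xi)\in E$. The path $P$ gives a sequence $f_0,\ldots,f_m$ of faces inside $\Sigma$, alternately black and grey, in which each grey face joins its two neighbours in $\xi$. We have $f_0\in X(\omega)$ and $f_m\in Y(\omega)$. Let $t$ be minimal with $f_t\in Y(\omega)$, and let $r\le t$ be maximal with $f_r\in X(\omega)$. Form $\omega'$ from $\omega$ by making $f_r$ and $f_t$ entirely black.

We claim that $f_r\in X(\omega')$ and $f_t\in Y(\omega')$. If $r=t$, this is (S3). If $r<t$, then $f_t\notin X(\omega)$. After recolouring $f_r$, the set $X$ contains $f_r$ by (S3), and omits $f_t$ by (S2). By (S1) it is then unaffected by recolouring $f_t$. The argument for $Y$ is the same, since $f_r\notin Y(\omega)$.

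Together with (S2), this shows that $(\omega',\xi)$ gives the same indices $r$ and $t$ as $(\omega,\xi)$. For fixed $\xi$, the configurations $\omega'$ arising from different pairs $(r,t)$ are therefore distinct. For each pair, forcing two given faces to be black costs a factor of at most $p_0^2$. So the set $E'$ of resulting pairs $(\omega',\xi)$ has probability at least $p_0^2\Pr(E)$, and is visible.

Now let $(\omega',\xi)\in E'$. In $\omega'*\xi$, the crossings bounding $A(\omega')$ and $B(\omega')$ are black, and so are $f_r$ and $f_t$. The faces $f_j$ with $r<j<t$ take their colourings from $\xi$. Hence there is a connected black subset of $\Sigma$ meeting both of the disjoint regions $A(\omega')$ and $B(\omega')$, and it must meet both crossings. Thus it is visible that crossings of $R_i$ and $R_{i+1}$ are joined within $\Sigma$. By \eqref{tall}, $U_i$ visibly has a vertical crossing. This contradiction proves \eqref{claim}.

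\smallskip
\emph{5. Long crossings.}
By continuity, there is an $a'>a$ with $\beta(a')<\beta+s/4$. Choose
\[
 a<a_1<a_2<a'\qquad\text{and}\qquad \beta+s/4<b_1<b_2<\beta+s/2.
\]
By \eqref{claim} and (V3), every $a_2$-by-$b_1$ rectangle is visibly crossed horizontally, and every $a_1$-by-$b_2$ rectangle vertically. In particular, every $a_1$-by-$b_1$ rectangle is visibly crossed in both directions. Arrange $a_2$-by-$b_1$ rectangles in a row, overlapping in $a_1$-by-$b_1$ rectangles. By (V2), rectangles of height $b_1$ and any width are visibly crossed horizontally. Similarly, rectangles of width $a_1$ and any height are visibly crossed vertically. When $M$ is large, four such rectangles form a frame around $M\DD$ inside $2M\DD$, and a last application of (V2) completes the proof.
\end{proof}

\section{Finding the right ellipses}\label{sec_shape}

To apply Theorem~\ref{rsw} we need full scaling sequences. In~\cite{BR} suitable rectangles are supplied by self-duality. We use instead the narrowest parallelogram of a given height that is reasonably likely to be crossed, allowing all possible slants.

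\begin{theorem}\label{ellipses}
Let the model be black-positive, without exponential decay. There are constants $c>0$ and $M_0$, and for all large $h$ ellipses $K_h$ centred at the origin, such that $K_h$ has height between $2h$ and $2M_0h$, $r(K_h)\to\infty$, and
\[
 \Pr(\Ob(K_h))\ge c.
\]
If the dual model satisfies the same hypotheses, then we may also ensure that $\Pr(\Ow(K_h))\ge c$.
\end{theorem}

We begin with the construction. Given a large $h$, set $t=\sqrt{\log h}$. Call a parallelogram \emph{admissible} if
\begin{itemize}
\item it has two horizontal sides, at distance $h$;
\item the lines containing its other two sides are at distance at least $t$;
\item with probability at least $c_0/4$, a black path within it joins its horizontal sides.
\end{itemize}
Note that if all grey faces within distance $2d$ of a line segment are black, then a black path follows the segment to within distance $2d$: we need only go around the white faces, which are pairwise non-adjacent. By independence, a sufficiently wide rectangle is therefore admissible.

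Let $\Pi_h$ be an admissible parallelogram whose base is less than twice the infimum of all admissible bases. Let $T_h$ be a linear map taking the unit square to a translate of $\Pi_h$, with horizontal sides going to horizontal sides. Then $T_h\DD$ has height $2h$, and $r(T_h\DD)\ge t/2$.

\begin{lemma}\label{fullb}
For any $h_n\to\infty$, the scaling sequence $(T_{h_n})$ is full.
\end{lemma}
\begin{proof}
In the rescaled coordinates $\Pi_h$ is a unit square, so the functional $y$ is active. Suppose that $f=x-\sigma y$ is inactive for some $\sigma$. Let $K=\{|f|\le1/16,\ |y|\le1\}$. A path witnessing $\Armb(K)$ either has $f$ varying by $1/16$, which is negligible, or joins the horizontal sides of one of the parallelograms
\[
 \Pi^\pm=\{|f|\le1/8,\ 1\le\pm y\le2\}.
\]
By Lemma~\ref{fsc}, for all $n$ in some member of the ultrafilter, one of these is crossed with probability at least $c_0/4$. It has the same height as $\Pi_h$ and a quarter of its base, so it is not admissible. Hence, in the original coordinates, the strip $\{|f|\le1/8\}$ has width less than $t$.

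Still in the original coordinates, the central line of $\Pi^\pm$ has length at least $h$. Along it choose $\lfloor h/(10t)\rfloor$ points spaced $10t$ apart. At each point take a centred segment of length $4t$ perpendicular to the strip. Independently for the different segments, a black path follows the segment with probability at least $p_0^{O(t)}=h^{-o(1)}$. So with probability tending to $1$ one of these paths exists, and $f$ varies by at least $1/4$ along it. Since $r(T_h\DD)\ge t/2$, the path lies in a bounded region after rescaling. Thus $f$ is active after all.
\end{proof}

\begin{lemma}\label{fullw}
If the dual does not have exponential decay, then a scaling sequence that is full for black paths is also full for white paths.
\end{lemma}
\begin{proof}
Suppose that $f\ne0$ is inactive for white paths, and take $(f,g)$ as coordinates. Since $f$ is active for black paths, (V1) and (V3) give $\delta,\ell,c'>0$ such that every $4\delta$-by-$\ell$ rectangle has a black crossing in the $f$-direction with limiting probability at least $c'$. By independence, if $L$ is large then each of the two rectangles $\{|f|\le2\delta,\ L\le\pm g\le2L\}$ has such a crossing with limiting probability at least $1-c_0/4$.

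Let $K=\{|f|\le\delta,\ |g|\le L\}$. A path witnessing $\Armw(K)$ either has $f$ varying by $\delta$, or crosses one of these two rectangles in the $g$-direction. So $\lim\Pr(\Armw(K))\le c_0/2$, contradicting Lemma~\ref{fsc} for the dual.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ellipses}]
We claim that there is an integer $M_0$ such that, for every $h\ge M_0$, some positive integer $M\le M_0$ satisfies $\Pr(\Ob(MT_h\DD))\ge1/M_0$. Otherwise, for each large $n$ there is an $h_n\ge n$ for which this probability is less than $1/n$ for all $M\le n$. Then, for the scaling sequence $(T_{h_n})$, the event $\Ob(M\DD)$ is negligible for every integer $M$. This contradicts Lemma~\ref{fullb} and Theorem~\ref{rsw}. We may thus take $K_h=MT_h\DD$, with $M$ depending on $h$ as in the claim.

For the second statement, apply the same argument to the smaller of the black and white circuit probabilities, using Lemma~\ref{fullw} and Theorem~\ref{rsw} for both colours.
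\end{proof}

\section{From circuits to percolation}\label{sec_deduce}

We now use the following inequality of O'Donnell, Saks, Schramm and Servedio~\cite{OSSS}, whose use for phase transitions was developed in~\cite{DRT}. Let $\phi$ be a $\{0,1\}$-valued function on a finite product probability space. Suppose that $\phi$ is computed by a randomized algorithm that examines coordinates one at a time, and that no coordinate is examined with probability more than $\delta$. Then
\begin{equation}\label{osss}
 \mathrm{Var}(\phi)\le\delta\sum_i\Inf_i(\phi),
\end{equation}
where $\Inf_i(\phi)$ is the probability that resampling coordinate $i$ changes $\phi$.

\begin{lemma}\label{sprinkle}
If $\cH(\vecp)$ does not have exponential decay, then for every $0<\eps\le1$ the dual of $\cH(\vecp^{+\eps})$ has exponential decay.
\end{lemma}
\begin{proof}
By monotonicity we may assume that $\eps\le1/2$. For $\eps/2\le\tau\le\eps$, let $\Pr_\tau$ be the law obtained by recolouring each grey face black with probability $\tau$. The model $\Pr_{\eps/2}$ is black-positive and does not have exponential decay. Let $K_h$ and $c$ be given for it by Theorem~\ref{ellipses}.

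Since $r(K_h)\to\infty$, the events $\Ob(K_h)$ are independent along a sparse sequence of values of $h$. Almost surely infinitely many of them hold, so there is no infinite white cluster. Let $\pi(r)$ be the maximum, over faces $f$, of the $\Pr_{\eps/2}$-probability that a white path joins $f$ to a point at distance $r$ from $f$. Then $\pi(r)\to0$, and $\pi(r)$ also bounds the corresponding $\Pr_\tau$-probabilities.

Let $\phi$ be the indicator function of the complement of $\Armw(K_h)$, and let $g(\tau)=\Pr_\tau(\phi=1)$, so $g(\tau)\ge c$. To compute $\phi$, choose $j$ uniformly from $\{1,\ldots,m\}$, and explore the white clusters that meet the boundary of $(1+j/(m+1))K_h$, within the annulus. These $m$ curves are at mutual distance at least $r(K_h)/(m+1)$. So for large $h$, any given face is examined with probability at most
\[
 \frac1m+\pi\Bigl(\frac{r(K_h)}{3(m+1)}\Bigr).
\]
Letting $m$ grow slowly with $h$, this is at most some $\delta_h\to0$, uniformly in $\tau$.

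Write $\omega^f$ for $\omega$ with the grey face $f$ made black. If resampling $f$ changes $\phi$, then one of the two configurations has $\phi=0$, while $\phi(\omega^f)=1$. Differentiating the product measure and using \eqref{osss}, we obtain
\[
 g'(\tau)=\frac1{1-\tau}\sum_f\Pr_\tau\bigl(\phi(\omega)=0,\ \phi(\omega^f)=1\bigr)
 \ge\frac12\sum_f\Inf_f(\phi)\ge\frac{g(\tau)(1-g(\tau))}{2\delta_h}.
\]
Since $g\ge c$, it follows that $1-g(\eps)\le\exp(-c\eps/(4\delta_h))$. For large $h$ this is less than $c_0$, and Lemma~\ref{fsc} applies to the dual.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
A model with exponential decay does not percolate. So, by Lemma~\ref{peierls}, a model and its dual cannot both have exponential decay, and if one does then the model is subcritical or supercritical. If neither does, apply Lemmas~\ref{sprinkle} and~\ref{peierls} to the model and to its dual. The last statement follows by stochastic domination.
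\end{proof}

\begin{remark}
By Lemma~\ref{fsc}, exponential decay is equivalent to a strict inequality for the probability of an event depending on finitely many faces. Hence the subcritical and supercritical vectors form open sets. A continuous curve of vectors that increases with respect to $\prec$, and passes from one set to the other, therefore contains exactly one critical vector.
\end{remark}

\section{On the critical surface}\label{sec_crit}

From now on the model is non-degenerate and critical, so Theorem~\ref{ellipses} applies with both colours. Call the ellipses $K_h$ \emph{good}, taking $h\ge h_0$ so that they are all thick. By \emph{$K$-coordinates} we mean linear coordinates in which $K$ is the unit disc. The main point of this section is that a good ellipse is determined by its area, up to bounded factors.

\begin{lemma}\label{tube}
For every $\ell$ there is a $g(\ell)>0$ with the following property. Let $K$ be good, and consider a rectangle of length $\ell$ and width $5$ in $K$-coordinates, in any position and orientation. Then each colour crosses it lengthwise with probability at least $g(\ell)$.
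\end{lemma}
\begin{proof}
Take points spaced $3/2$ apart along the central line of the rectangle, continuing just beyond both ends, and move each by at most $1/1000$ to a point of $\cL$. By Lemma~\ref{harris}, the translates of $\Ob(K)$ by these points all hold with probability at least some $g(\ell)>0$. Consecutive circuits surround overlapping unit discs. Neither can surround the other, since the centres are more than $1$ apart. So they meet, and the union of the circuits contains the required crossing. The same argument applies to white circuits.
\end{proof}

\begin{lemma}\label{compare}
For every $t\ge1$ there is an $F(t)$ with the following property. If $K$ and $K'$ are good, and $K'$ has semi-axes $a\ge b$ in $K$-coordinates, then $b\le t$ implies $a\le F(t)$.
\end{lemma}
\begin{proof}
Take the major axis of $K'$ to be horizontal. If $\Ob(K')$ holds, then $[-a,a]\times[-2t,2t]$ has a black horizontal crossing. This rectangle contains $\lfloor a/5\rfloor$ vertical strips of width $5$, separated by gaps of width $5$. Independently, each strip has a white vertical crossing with probability at least $g(4t)$. Hence $c\le(1-g(4t))^{\lfloor a/5\rfloor}$.
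\end{proof}

The heights of $K_h$ and $K_{2h}$ are within a factor $2M_0$ of each other. So Lemma~\ref{compare} applies to this pair with $t=2M_0$, and shows that $|K_{2h}|/|K_h|$ is bounded above. Since $|K_h|\to\infty$, for each large $\la$ we may choose a good ellipse $K(\la)$ with $\la^2\le|K(\la)|\le C\la^2$. In Lemma~\ref{compare} we have $ab=|K'|/|K|$. Thus, for large $\la$ and $\la'$:
\begin{align}
 &\text{for each $t$ there is a $\mu$ such that $tK(\la)\subset K(\la')$ when $\la'\ge\mu\la$;}\label{grow}\\
 &\text{for each $\mu$ there is a $t$ such that $K(\la')\subset tK(\la)$ when $\la'\le\mu\la$.}\label{slow}
\end{align}
Indeed, $ab>tF(t)$ forces $b>t$, while $ab\le t^2$ forces $a\le F(t)$.

\begin{proof}[Proof of Theorem~\ref{th2}]
Let $S_\la$ be any maps of determinant $1$ such that
\begin{equation}\label{Sdef}
 C^{-1}K(\la)\subset\la S_\la\DD\subset CK(\la)
\end{equation}
for some constant $C$. Such maps exist, since $|K(\la)|$ is of order $\la^2$.

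Fix a rectangle $R$, and view the plane through $(\la S_\la)^{-1}$. By \eqref{grow} we can choose a constant $\mu$ such that $K'=K(\la/\mu)$ now has diameter less than $1/100$ of the shorter side of $R$. By \eqref{slow}, $K'$ contains a disc whose radius is bounded below as $\la\to\infty$. Each of the two midlines of $R$, slightly extended, therefore has bounded length in $K'$-coordinates. Applying Lemma~\ref{tube} along them, we see that a black crossing of $R$ in one direction, and a white crossing in the other, each have probability bounded away from $0$. This proves \eqref{box}.

Next, by \eqref{grow} and \eqref{slow} there are $\mu>1$ and $C'$ such that
\begin{equation}\label{nest}
 4K(\la)\subset K(\mu\la)\subset C'K(\la)
\end{equation}
for all $\la\ge\la_0$. Iterating, and using \eqref{slow} for intermediate values of $\la$, we find that $r(K(\la))$ is at least a constant times a positive power of $\la$. The shorter semi-axis of $\la S_\la\DD$ is $\la/\|S_\la\|$, so the bound on $\|S_\la\|$ follows.

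By \eqref{nest}, the events $\Ow(K(\mu^j\la_0))$ are independent. The number of the corresponding annuli that separate $v$ from the points at distance $r$ from $v$ is at least a constant times $\log r$. Each contains a white circuit with probability at least $c$, and this gives the upper bound on $\Pr(v\to r)$.

Finally, $\Pr(\Armb(r\DD))\ge c_0$ by Lemma~\ref{fsc}. On this event, one of the $O(r)$ vertices $v'$ near the circle of radius $r$ satisfies $v'\to r-O(1)$. So for some $v'$ this has probability at least a constant times $1/r$. By periodicity we may take $v'$ within distance $O(1)$ of $v$. Joining $v$ to $v'$ by making $O(1)$ faces black costs only a constant factor, and the lower bound follows.
\end{proof}

\section{Removing the distortion}\label{sec_conj}

Let $a\ge b$ now denote the Euclidean semi-axes of $K(\la)$. If $a/b$ is bounded as $\la\to\infty$, then the identity satisfies \eqref{Sdef}. So to prove Theorem~\ref{th3} it suffices to bound $a/b$. Note that $b\to\infty$.

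\subsection{Rotations}

\begin{proof}[Proof of Theorem~\ref{th3}(a)]
A fixed linear change of coordinates does not affect whether $a/b$ is bounded, so we work in the coordinates of the statement. Call a rectangle \emph{standard} if it has length $10a$ and width $5b$, and is parallel to the major axis of $K(\la)$. By Lemma~\ref{tube}, each colour crosses each standard rectangle lengthwise with probability at least $c_1=g(10)$.

Apply the rotation to such a crossing, and then the equivalence, which moves paths by only $O(1)$. We obtain a rectangle $R$ of length $a$ and width $6b$, at angle $\theta$ to the major axis, that one of the colours crosses lengthwise with probability at least $c_1$.

Let $\ell=10b/|\sin\theta|$. Along the axis of $R$ choose at least $a/\ell-3$ points that are at distance at least $\ell$ from each other and from the ends of $R$. The standard rectangles centred at these points are at mutual distance at least $5b$, and each runs right across $R$. A lengthwise crossing of any one of them by the opposite colour blocks $R$. Hence $c_1\le(1-c_1)^{a/\ell-3}$, and $a/b$ is bounded.
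\end{proof}

\subsection{Triangulations}

Let $\Gamma$ be a finite connected cubic plane graph, and colour its faces by tossing fair coins. The edges separating different colours form the \emph{interface}. It is a uniformly random even subgraph of $\Gamma$, and so a disjoint union of circuits. For a circuit $\gamma$, let $m(\gamma)$ be the probability that $\gamma$ is part of the interface. Let $\Gamma-\gamma$ be the graph obtained by deleting the edges of $\gamma$.

The orthogonality in the proof below is the `finite orthogonality' proposition of~\cite[Section 2]{OAIcardy}, where it is a step towards Cardy's formula for Voronoi percolation. Subgraphs with prescribed odd vertices were used in a similar way by Khristoforov and Smirnov~\cite{KhS}. We include a short proof.

\begin{lemma}\label{energy}
Let $\cF$ be a family of circuits of $\Gamma$, and for each $\gamma\in\cF$ choose a component $C_\gamma$ of $\Gamma-\gamma$. For an edge $e$ set
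\[
 u(e)=\sum_{\gamma\in\cF:\ e\in C_\gamma}m(\gamma),\qquad\text{and let}\qquad \nu=\sum_{\gamma\in\cF}m(\gamma).
\]
Writing $e_0(t),e_1(t),e_2(t)$ for the edges at a vertex $t$ of $\Gamma$ in anticlockwise order, we have
\[
 \sum_t\ \sum_{0\le i<j\le2}\bigl(u(e_i(t))-u(e_j(t))\bigr)^2\le2\nu.
\]
\end{lemma}
\begin{proof}
Consider complex functions on the pairs $(\gamma,C)$, where $\gamma$ is any circuit and $C$ is a component of $\Gamma-\gamma$. Give them the inner product in which $(\gamma,C)$ has weight $m(\gamma)$. With $\zeta=e^{2\pi\mathrm i/3}$, define
\[
 Z_t(\gamma,C)=\sum_{j=0}^2\zeta^j\,1_{\{e_j(t)\in C\}}.
\]
If $\gamma$ avoids $t$, then the three edges at $t$ lie in one component, and $Z_t(\gamma,C)=0$. If $\gamma$ passes through $t$, let $j_t(\gamma)$ be the index of the edge at $t$ that it omits. Then $Z_t(\gamma,C)$ equals $\zeta^{j_t(\gamma)}$ for the component containing $t$, and vanishes for the others. At most one circuit of the interface passes through $t$, so $\|Z_t\|\le1$.

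For $t\ne t'$, the inner product $\langle Z_t,Z_{t'}\rangle$ is the sum of $m(\gamma)\zeta^{j_t(\gamma)-j_{t'}(\gamma)}$ over the circuits $\gamma$ through $t$ and $t'$ for which these two vertices are connected in $\Gamma-\gamma$. Now $m(\gamma)$ is proportional to the number of even subgraphs of $\Gamma-\gamma$. If $t$ and $t'$ are connected in $\Gamma-\gamma$, this is also the number of subgraphs of $\Gamma-\gamma$ whose odd vertices are exactly $t$ and $t'$. If they are not connected, there are no such subgraphs. Adding back the edges of $\gamma$, we see that $\langle Z_t,Z_{t'}\rangle$ is proportional to
\[
 \sum_\Theta\ \sum_{\gamma\subset\Theta:\ t,t'\in\gamma}\zeta^{j_t(\gamma)-j_{t'}(\gamma)},
\]
where $\Theta$ runs over the subgraphs of $\Gamma$ whose odd vertices are exactly $t$ and $t'$.

All other vertices of $\Theta$ have degree $0$ or $2$. So the inner sum is empty unless $\Theta$ contains three internally disjoint paths from $t$ to $t'$. In that case it has three terms, one for each omitted path. By planarity, the paths have opposite cyclic orders at their two ends, so $j_t+j_{t'}$ has the same value $l$ modulo $3$ in all three terms. The inner sum is then $\sum_j\zeta^{2j-l}=0$. Thus the $Z_t$ are orthogonal.

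Let $\Phi$ be the indicator function of $\{(\gamma,C_\gamma):\gamma\in\cF\}$. Then $\|\Phi\|^2=\nu$ and $\langle Z_t,\Phi\rangle=\sum_j\zeta^ju(e_j(t))$. For real numbers $u_j$ we have $|\sum_j\zeta^ju_j|^2=\frac12\sum_{i<j}(u_i-u_j)^2$, so the result is Bessel's inequality.
\end{proof}

The lemma says that a family of interfaces surrounding a region gives a function of small Dirichlet energy. This is impossible if the interfaces are confined to a long thin annulus.

\begin{proof}[Proof of Theorem~\ref{th3}(b)]
Let $G$ be the triangulation. Represent site percolation on $G$ by taking a hyperedge for each site, a vertex for each edge and a dual vertex for each triangle. Each hyperedge is in its top or bottom state with probability $1/2$. Two sites lie in a common triangle exactly when they are adjacent, so this model is approximately self-dual, as observed in~\cite[Section 2]{BR}. It is non-degenerate, and critical by Corollary~\ref{c1}. Each monochromatic curve stays within distance $O(1)$ of a curve of the same colour in the corresponding colouring of the faces of the cubic graph $\Gamma$ dual to $G$, and conversely.

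Let $K=K(\la)$, with $\la$ large, and let $\mu$ and $C'$ be as in \eqref{nest}. With probability at least $c^2$, the independent events $\Ob(K)$ and $\Ow(K(\mu\la))$ both hold. Then, in the colouring of $\Gamma$, a black closed curve surrounds $K/2$, and is itself surrounded by a white closed curve inside $3C'K$. The outer boundary of the cluster of the black curve is a circuit of the interface. So if $\cF$ is the family of circuits of $\Gamma$ that lie in $3C'K$ and surround $K/2$, then
\[
 \nu=\sum_{\gamma\in\cF}m(\gamma)\ge c^2.
\]
To make $\Gamma$ finite, add to it a simple closed curve far outside $3C'K$, crossing edges transversally, and delete everything beyond this curve. This does not change $m(\gamma)$ for $\gamma\in\cF$.

The boundaries of the faces meeting a line segment of length $\ell\ge1$ form a connected subgraph of $\Gamma$. It has $O(\ell)$ edges, all within distance $O(1)$ of the segment. In particular, for $\gamma\in\cF$, the edges meeting $K/4$ all lie in one component of $\Gamma-\gamma$, which we take as $C_\gamma$. This component lies inside $\gamma$, since the vertices of $\gamma$ have degree $1$ in $\Gamma-\gamma$. Hence the function $u$ of Lemma~\ref{energy} equals $\nu$ on the edges meeting $K/4$, and vanishes on the edges meeting the complement of $3C'K$.

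Now take segments parallel to the minor axis of $K$, running from points of the major axis in $K/4$ to the exterior of $4C'K$, and spaced a large constant distance apart. Following them, we find at least $c_2a$ vertex-disjoint paths in $\Gamma$, each with at most $C_2b$ edges, along which $u$ falls from $\nu$ to $0$. Here $c_2,C_2>0$ do not depend on $\la$. By the Cauchy--Schwarz inequality and Lemma~\ref{energy},
\[
 c_2a\cdot\frac{\nu^2}{C_2b}\le2\nu.
\]
Hence $a/b\le2C_2/(c_2c^2)$, as required.
\end{proof}

The natural statement, which we have not been able to prove, is that $a/b$ is bounded for \emph{every} non-degenerate critical model. By Theorem~\ref{th2} and its proof, this would give the conjecture of Bollob\'as and Riordan in full, with self-duality weakened to criticality. The proof of Lemma~\ref{energy} depends on the interface being a uniformly random even subgraph, which fails for a general hyperlattice. For self-dual models whose duality is a translation, a half turn or a reflection, and to which neither Theorem~\ref{th3} nor the star--triangle transformation applies, the best that we can show is $\|S_\la\|=O(\la^{1-\alpha})$.

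\end{document}
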